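\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\push}{\operatorname{Push}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Homomorphisms between Torelli groups]{Superrigidity of homomorphisms between Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed orientable surface of genus at least eight.
We prove that a homomorphism from the Torelli group of $S$ into the Torelli group of any surface, or more generally into any pure subgroup of any mapping class group, either has abelian image or is induced by a homeomorphism.
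The homomorphism is not assumed to be injective, and the genus of the target is not bounded.
As an application, we determine all homomorphisms from a principal congruence subgroup of the mapping class group of $S$ into a principal congruence subgroup of level at least three of any mapping class group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

By a surface we mean a compact, connected and oriented one of negative Euler characteristic, and $S_{g,p}$ stands for the surface of genus $g$ with $p$ boundary components.
The {\it mapping class group} $\Mod(S)$ of a surface $S$ consists of the isotopy classes of its orientation-preserving homeomorphisms, isotopies being free on the boundary.
The {\it Johnson kernel} $\calk(S)$ is the subgroup generated by the Dehn twists about separating curves, and the {\it Torelli group} $\cali(S)$ is generated by $\calk(S)$ and the bounding pair maps.
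For closed $S$, the latter is the kernel of the action on $H_1(S;\Z)$.
The kernel of the action on $H_1(S;\Z/\ell\Z)$ is the {\it principal congruence subgroup} $\Mod(S)[\ell]$ of level $\ell$.

Much is known about injective homomorphisms between such groups.
Isomorphisms between finite index subgroups of $\cali(S)$ or of $\calk(S)$ are induced by homeomorphisms, by work of Farb--Ivanov \cite{farb-ivanov}, Brendle--Margalit \cite{bm} and Kida \cite{kida}, and Brendle--Margalit \cite{bm-normal} extended this to a large class of normal subgroups.
Kida \cite{kida-cohopf} proved that, apart from finitely many $S$, every injective homomorphism from a finite index subgroup of $\cali(S)$ into $\cali(S)$ is induced by a homeomorphism, and similarly for $\calk(S)$.
These groups are therefore co-Hopfian.
For finite index subgroups of $\Mod(S)$, see Shackleton \cite{sha} and the references there.
In all these results the homomorphism is injective, and the target surface is no more complex than $S$.

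The analogy with Margulis superrigidity suggests that neither assumption should be needed: apart from degenerate cases, homomorphisms should come from maps between surfaces.
For mapping class groups this expectation is attributed to Mirzakhani; see \cite{as-survey}.
When the domain is the whole group $\Mod(S_{g,0})$, it has been confirmed for targets of genus less than $g$ by Harvey--Korkmaz \cite{hk}, of genus at most $2g-1$ by Aramayona--Souto \cite{as}, and of genus at most $6\cdot 2^{g-4}$ by De Pool \cite{depool-hom}, under mild lower bounds on $g$.
De Pool also classifies, for arbitrary targets, the homomorphisms that send Dehn twists to multitwists.
These proofs rely on torsion elements or on the braid relations between Dehn twists, and the Torelli group has neither.
To our knowledge, even the endomorphisms of $\cali(S)$ have not been classified.

We remove both assumptions for the Torelli group of a closed surface.
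A subgroup of a mapping class group is called {\it pure} if all its elements are pure in the sense of Ivanov (see Section \ref{subsec-pure}).
For every surface $S'$, the groups $\cali(S')$ and $\Mod(S')[m]$ with $m\geq 3$ are pure.

\begin{thm}\label{thm-main}
Let $S$ be a closed surface of genus $g\geq 8$, let $S'$ be any surface, and let $f\colon \cali(S)\to \Mod(S')$ be a homomorphism with pure image.
Then one of the following holds.
\begin{enumerate}
\item[(i)] The image of $f$ is abelian, and $f$ factors through $\cali(S)/\calk(S)$.
\item[(ii)] There is a homeomorphism $F\colon S\to S'$ with $f(\gamma)=F\gamma F^{-1}$ for all $\gamma\in \cali(S)$.
\end{enumerate}
\end{thm}

The group $\cali(S)/\calk(S)$ is free abelian of finite rank, so this is a complete classification.
The following is an immediate consequence.

\begin{cor}\label{cor-torelli}
Let $S$ and $S'$ be as in Theorem \ref{thm-main}.
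A homomorphism $\cali(S)\to \cali(S')$ with non-abelian image is an isomorphism induced by a homeomorphism from $S$ onto $S'$.
In particular, every endomorphism of $\cali(S)$ is an automorphism or has abelian image.
\end{cor}

For congruence subgroups the abelian case disappears.

\begin{thm}\label{thm-level}
Let $S$ and $S'$ be as in Theorem \ref{thm-main}, and let $\Gamma$ be a finite index subgroup of $\Mod(S)$ containing $\cali(S)$.
Then
\begin{enumerate}
\item[(i)] every non-trivial homomorphism $\Gamma\to \Mod(S')$ with pure image is induced by a homeomorphism from $S$ onto $S'$;
\item[(ii)] for $\ell\geq 1$ and $m\geq 3$, there is a non-trivial homomorphism $\Mod(S)[\ell]\to \Mod(S')[m]$ if and only if $S'$ is homeomorphic to $S$ and $m$ divides $\ell$.
\end{enumerate}
\end{thm}

Let us comment on the hypotheses.
Aramayona--Leininger--Souto \cite{als} use coverings to embed $\Mod(S)$ in the mapping class group of a closed surface of larger genus.
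Restricting their embedding shows that purity cannot be dropped from Theorem \ref{thm-main}, and that $\cali(S)$ cannot be replaced there by an arbitrary finite index subgroup.
We do not classify homomorphisms with non-pure image.
Nor do we treat $\calk(S)$ as a domain, since bounding pair maps are essential to our argument.
The bound $g\geq 8$ is probably not optimal.

The difficulty in Theorem \ref{thm-main} is that nothing limits the size of $S'$, so that the usual counting of disjoint curves gives no information.
We use instead the fact that a one-holed torus carries an infinite family of simple loops $a^nb$.
Pushing along these loops gives multitwists, and we show that two multitwists $A$ and $B$ for which all $A^nB$ and $B^{-n}A$ are multitwists must look like a pair of point pushes wherever they fail to commute.
The Milnor--Wood inequality shows that such pairs occur next to every curve about which the image of a separating twist twists.
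They fit together into a copy of each side of the separating curve, and this leaves no room for anything else in $S'$.

Several ingredients have precedents.
Lemma \ref{lem-fathi} is a variant for multitwists of results of Fathi \cite{fathi}.
Lemma \ref{lem-braid} is a case of a theorem of De Pool \cite{depool-braid}, for which we give a short proof.
Commutator relations were used to exclude pseudo-Anosov components by Bridson \cite{bridson}.
The use of Zariski density in Lemma \ref{lem-spread} follows Church--Ershov--Putman \cite{cep}.
Disc-pushing subgroups and their Euler classes are central to the work of Chen--Salter \cite{cs} on sections of the Birman exact sequence.

Section \ref{sec-pre} collects notation and known results.
Section \ref{sec-pair} proves the rigidity of pairs of multitwists, and does not involve the Torelli group.
In Section \ref{sec-bp} we show that bounding pair maps are sent to multitwists, and in Section \ref{sec-push} we determine the images of disc-pushing subgroups.
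Theorems \ref{thm-main} and \ref{thm-level} are proved in Sections \ref{sec-main} and \ref{sec-level}.


\section{Preliminaries}\label{sec-pre}

We refer to \cite{fm} for standard facts about mapping class groups.

\subsection{Terminology}\label{subsec-term}

Let $Z$ be a surface.
A {\it curve} in $Z$ is the isotopy class of an essential, non-peripheral simple closed curve.
Two curves {\it intersect} if their geometric intersection number $i(\cdot,\cdot)$ is positive, and are {\it disjoint} otherwise.
A {\it multicurve} is a finite, possibly empty, set $\sigma$ of disjoint curves, and $Z_\sigma$ is the result of cutting $Z$ along it.
The Dehn twist about a curve $\alpha$ is written $t_\alpha$.
A {\it multitwist} is a product $A=\prod_{\alpha\in\sigma}t_\alpha^{m_\alpha}$ over a multicurve $\sigma$, with non-zero {\it exponents} $m_\alpha$.
We write $\supp A=\sigma$.
The identity counts as a multitwist.

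A {\it $k$-handle} is a subsurface homeomorphic to $S_{k,1}$.
A {\it BP map} is an element $t_ct_{c'}^{-1}$, where $c$ and $c'$ are distinct disjoint non-separating curves whose union separates.
It has {\it genus one} if $c\cup c'$ bounds a subsurface homeomorphic to $S_{1,2}$.

Suppose that a point $*$ of a surface is marked.
For a loop $a$ based at $*$, let $\push(a)$ be the corresponding point-pushing map.
We choose conventions so that $\push$ is a homomorphism.
If $a$ is simple, then $\push(a)$ is the product of the twists, with exponents $1$ and $-1$, about the two push-offs of $a$.
Two simple loops based at $*$ form a {\it dual pair} if they meet only at $*$ and cross there.
If $(a,b)$ is a dual pair, then for every $n$ the classes $a^nb$ and $b^{-n}a$ are represented by simple non-separating loops.
Indeed, they are images of $b$ and $a$ under powers of twists about push-offs of $a$ and $b$.

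\subsection{The Torelli group and its subgroups}\label{subsec-tor}

Let $S$ be a closed surface of genus $g\geq 3$.
For a $k$-handle $\Sigma\subset S$, let $\cali(\Sigma)$ denote the group of elements of $\cali(S)$ supported in $\Sigma$.

\begin{thm}[\cite{johnson-gen}, \cite{johnson2}, \cite{johnson3}]\label{thm-johnson}
Put $H=H_1(S;\Q)$.
\begin{enumerate}
\item[(i)] The group $\cali(S)/\calk(S)$ is the quotient of the abelianization of $\cali(S)$ by its torsion subgroup.
Its tensor product with $\Q$ is the irreducible $\Sp(H)$-module $\wedge^3H/H$.
\item[(ii)] Let $\Sigma\subset S$ be a $k$-handle with $3\leq k<g$.
Then $\cali(\Sigma)$ is generated by the BP maps whose curves bound a copy of $S_{1,2}$ in $\Sigma$, and there is an equivariant isomorphism $H_1(\cali(\Sigma);\Q)\cong \wedge^3H_1(\Sigma;\Q)$.
\end{enumerate}
\end{thm}

View $S_{g,1}$ as a disc with $g$ numbered $1$-handles (that is, one-holed tori) attached in order along its boundary.
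Church and Putman \cite{cp} prove that, for $g\geq 3$, the Torelli group of $S_{g,1}$ relative to the boundary is generated by the Torelli groups of the $3$-handles formed by the disc and three of these tori; see also \cite{cep}.
Each such $3$-handle can be isotoped off one of the four $2$-handles formed by the tori numbered $2j-1$ and $2j$, for $1\leq j\leq 4$.
Any two systems of four disjoint $2$-handles in $S$ differ by a homeomorphism, so we obtain the following.

\begin{thm}[\cite{cp}]\label{thm-cp}
Let $g\geq 8$, let $X_1,\ldots,X_4$ be disjoint $2$-handles in $S$, and let $X_j^c$ be the closure of $S\setminus X_j$.
Then the four groups $\cali(X_j^c)$ generate $\cali(S)$.
\end{thm}

Let $\Sigma\subset S$ be a $k$-handle with $2\leq k<g$ and boundary $s$.
Collapsing $s$ to a point $*$ gives a closed surface $\bar\Sigma$.
The {\it disc-pushing subgroup} $P(\Sigma)<\cali(\Sigma)$ consists of the mapping classes supported in $\Sigma$ that induce point-pushing maps of $(\bar\Sigma,*)$.
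It is isomorphic to the fundamental group of the unit tangent bundle of $\bar\Sigma$, and is a central extension
\[1\to \langle t_s\rangle\to P(\Sigma)\to \pi_1(\bar\Sigma,*)\to 1.\]
We write $\tilde a$ for a lift of $a\in\pi_1(\bar\Sigma,*)$ to $P(\Sigma)$.
If $a$ is a simple non-separating loop, then $\tilde a$ is the product of a BP map and a power of $t_s$.
Every dual pair generates the same subgroup as the first pair of some standard generating system $a_1,b_1,\ldots,a_k,b_k$, and for such a system
\begin{equation}\label{eq-euler}
[\tilde a_1,\tilde b_1]\cdots[\tilde a_k,\tilde b_k]=t_s^{\pm(2k-2)}.
\end{equation}

\subsection{Pure subgroups}\label{subsec-pure}

An element of $\Mod(Z)$ is {\it pure} if it preserves each boundary component of $Z$ and, for some multicurve $\sigma$, it fixes each curve of $\sigma$ together with its two sides and induces the identity or a pseudo-Anosov class on each component of $Z_\sigma$.
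The components of the second kind are its {\it pseudo-Anosov components}.
They are canonical, and a pure element without pseudo-Anosov components is a multitwist.
The groups $\Mod(Z)[m]$ with $m\geq 3$ are pure by \cite[Chapter 1]{iva}, and $\cali(Z)$ is pure by \cite[Appendix]{kida}.
A subgroup is {\it irreducible} if it preserves no non-empty multicurve.

\begin{thm}[\cite{iva}]\label{thm-iva}
Let $G$ be a pure subgroup of $\Mod(Z)$.
\begin{enumerate}
\item[(i)] The group $G$ is torsion-free.
If it preserves a multicurve $\sigma$, then it fixes each curve of $\sigma$ together with its sides, and it induces a pure subgroup of $\Mod(Q)$ for each component $Q$ of $Z_\sigma$.
\item[(ii)] If $G$ is irreducible, then each of its non-trivial normal subgroups contains a pseudo-Anosov element.
\item[(iii)] The centralizer in $G$ of a pseudo-Anosov element of $G$ is infinite cyclic.
\end{enumerate}
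\end{thm}

In particular, an element of $G$ commuting with $\gamma\in G$ preserves each pseudo-Anosov component of $\gamma$.
If $\gamma$ is a multitwist, it fixes each curve of $\supp\gamma$.

\subsection{The two lines associated to a curve}\label{subsec-line}

Give the interior of $Z$ a complete hyperbolic metric of finite area.
Let $e$ be a curve, $\tilde e$ a lift of its geodesic to the hyperbolic plane, and $z$ a generator of the group of deck transformations preserving $\tilde e$.
The end points of $\tilde e$ cut the circle at infinity into two open intervals $I_+$ and $I_-$, one for each side of $e$.
We identify each of them with $\R$ in such a way that $z$ acts by $x\mapsto x+1$.
An element of $\Mod(Z)$ fixing $e$ and its sides has lifts preserving $\tilde e$.
In what follows, a {\it lift} means one of these.
Lifts commute with $z$, are unique up to powers of $z$, and act on $I_\pm$ by increasing homeomorphisms.

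Let $\sigma$ be a multicurve containing $e$, and let $Q_\pm$ be the component of $Z_\sigma$ on the side $\pm$ of $e$.
Let $L_\pm\subset I_\pm$ be the non-empty set of limit points of the lift of $Q_\pm$ adjacent to $\tilde e$.
We will use the following standard facts.
\begin{itemize}
\item[(L1)] If $\gamma$ induces the identity on $Q_+$, then each lift of $\gamma$ acts on $L_+$ as a power of $z$. The same holds for $Q_-$ and $L_-$.
\item[(L2)] If $\gamma$ is a multitwist with support in $\sigma$ and with exponent $m$ at $e$, then the two powers in (L1) differ by $\pm m$.
\end{itemize}

\begin{thm}[Milnor--Wood inequality; \cite{wood}, \cite{ehn}]\label{thm-mw}
In the group of increasing homeomorphisms of $\R$ commuting with $x\mapsto x+1$, a product of $n\geq 1$ commutators has translation number of absolute value at most $2n-1$.
\end{thm}


\section{Pairs of multitwists}\label{sec-pair}

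Let $A$ and $B$ be multitwists on a surface $Z$, and put the curves of $\supp A\cup\supp B$ in minimal position.
Take a connected component of their union which is not a single curve, and add to its regular neighborhood all complementary discs and peripheral annuli.
We call the resulting subsurface $W$ a {\it block} of $(A,B)$.
Both $A$ and $B$ fix the boundary curves of $W$, and they induce multitwists on $W$ whose supports together fill $W$.
All other curves of $\supp A\cup \supp B$ can be isotoped off $W$.
This section is devoted to the following statement.

\begin{prop}\label{prop-pair}
Let $A$ and $B$ be multitwists such that $A^nB$ and $B^{-n}A$ are multitwists for all $n\geq 1$.
Let $W$ be a block of $(A,B)$ with non-empty boundary.
Then $W$ is homeomorphic to $S_{1,2}$, and the following hold.
\begin{enumerate}
\item[(i)] Exactly two curves of $\supp A$ are essential in $W$. They cut $W$ into two pairs of pants, each containing one component of $\partial W$. The same is true of $\supp B$.
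\item[(ii)] If either component of $\partial W$ is collapsed to a marked point, then $A$ and $B$ induce the point-pushing maps along a dual pair of loops.
\end{enumerate}
\end{prop}

\subsection{Cancellation of twists}

\begin{lem}\label{lem-square}
If a curve $\alpha$ intersects $\supp B$, then $\alpha$ intersects $B^k\alpha$ whenever $|k|\geq 2$.
\end{lem}

\begin{proof}
Choose $e\in\supp B$ intersecting $\alpha$, with exponent $m$, and use the notation of Section \ref{subsec-line} with $\sigma=\supp B$.
Take a lift of $\alpha$ with end points $p\in I_-$ and $q\in I_+$, and take the lift of $B^k$ that fixes $L_-$ pointwise.
It sends $p$ and $q$ to points $p'$ and $q'$.
A homeomorphism of $\R$ that commutes with $z$ and has a fixed point moves each point by less than $1$.
By (L2) we thus have $|p'-p|<1$ and $|q'-q\mp km|<1$.
Since $|km|\geq 2$, either $p'<p+1$ and $q'>q+1$, or $p'>p-1$ and $q'<q-1$.
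In both cases a lift of $B^k\alpha$ crosses a lift of $\alpha$.
\end{proof}

Hence a multitwist fixes no curve that intersects its support.
In particular, commuting multitwists have disjoint supports, and their product is a multitwist.

\begin{lem}\label{lem-fathi}
Let $A$ and $B$ be multitwists whose supports together fill a surface $W$.
If $A^nB$ fixes a curve for every $n\geq 1$, then there is $\alpha\in\supp A$ with $B\alpha\in\supp A$.
\end{lem}

\begin{proof}
Choose curves $c_n$ with $Bc_n=A^{-n}c_n$.
After passing to a subsequence, there are $r_n>0$ such that $r_nc_n$ converges to a non-zero measured lamination $\mu$.
Then $r_nA^{-n}c_n$ converges to $B\mu$.

We use Dehn--Thurston coordinates \cite{ph} for a pants decomposition containing $\supp A$.
The map $A^{-n}$ changes only the twist coordinates at the curves $\alpha\in\supp A$, and it changes them by $\pm nm_\alpha i(c_n,\alpha)$, where $m_\alpha$ is the exponent.
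Both of the above sequences converge, so $nr_ni(c_n,\alpha)$ is bounded.
It follows that $\mu$ and $B\mu$ have zero intersection number with $\supp A$, and that they differ only in the weights they give to the curves of $\supp A$.
Thus the supports of $\mu$ and $B\mu$ have the same minimal components outside $\supp A$.

Let $\nu$ be a minimal component of $\mu$.
By the filling hypothesis, $\nu$ intersects $\supp B$.
Therefore $i(B^k\nu,\nu)>0$ for all large $k$ \cite[Lemma 4.2]{iva}, and the support of $\nu$ is not periodic under $B$.
If $B\nu$ is not a curve of $\supp A$, then it is again a component of $\mu$, being a component of $B\mu$.
As $\mu$ has finitely many components, iteration gives $j\geq 1$ with $B^j\nu\in\supp A$.
Likewise, if $\nu$ is not a curve of $\supp A$, then it is a component of $B\mu$, so that $B^{-1}\nu$ is a component of $\mu$.
Iteration gives $l\geq 0$ with $\alpha=B^{-l}\nu\in\supp A$.
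Now $\alpha$ and $B^{j+l}\alpha$ are disjoint, and Lemma \ref{lem-square} forces $j+l=1$.
\end{proof}

\begin{lem}\label{lem-cancel}
Let $A$ and $B$ be multitwists such that $A^nB$ is a multitwist for all $n\geq 1$.
If $\alpha\in\supp A$ intersects $\supp B$, then exactly one of $B\alpha$ and $B^{-1}\alpha$ belongs to $\supp A$, and its exponent in $A$ is the negative of that of $\alpha$.
\end{lem}

\begin{proof}
The curves $B\alpha$ and $B^{-1}\alpha$ intersect by Lemma \ref{lem-square}, so at most one of them belongs to $\supp A$.
For the rest we use induction on the cardinality of $\supp A$.
There is nothing to prove unless $(A,B)$ has a block $W$.
The multitwist $A^nB$ fixes the boundary curves of $W$.
It therefore induces a multitwist on $W$, and this fixes a curve in $W$.
By Lemma \ref{lem-fathi}, there is a curve $\alpha_0\in\supp A$ intersecting $\supp B$ with $B\alpha_0\in \supp A$.

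Let $m$ be the exponent of $\alpha_0$, and put $A_0=At_{\alpha_0}^{-m}t_{B\alpha_0}^m$.
This is a multitwist with support in $\supp A\setminus\{\alpha_0\}$, and
\[A_0^nB=t_{\alpha_0}^{-mn}(A^nB)t_{\alpha_0}^{mn}.\]
So the lemma holds for $(A_0,B)$.
Neither $\alpha_0$ nor $B^2\alpha_0$ belongs to $\supp A_0$, the latter because it intersects $\alpha_0$.
Consequently $B\alpha_0\notin\supp A_0$, which means that $B\alpha_0$ has exponent $-m$ in $A$.
All the remaining exponents of $A$ and $A_0$ agree, and the lemma follows.
\end{proof}

\subsection{The braid relation}

\begin{lem}[cf.\ \cite{depool-braid}]\label{lem-braid}
Let $D$ and $E$ be multitwists on a surface with non-empty boundary, and suppose that $DED=EDE$.
Then each curve $\alpha\in\supp D\setminus\supp E$ intersects exactly one curve $\beta\in \supp E$.
Moreover, $i(\alpha,\beta)=1$, and the exponents of $\alpha$ and $\beta$ are both $1$ or both $-1$.
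\end{lem}

\begin{proof}
The element $DE$ conjugates $D$ to $E$.
If $\alpha$ were disjoint from $\supp E$, then $DE$ would fix it, and it would belong to $\supp E$.
So $\alpha$ lies in a block $V$ of $(D,E)$, say of genus $h$ with $b\geq 1$ boundary components.
We restrict $D$ and $E$ to $V$.
The element $(DE)^3$ commutes with $D$ and $E$, and so permutes a filling set of curves.
Hence $DE$ has finite order.
It is non-trivial since $\supp D$ and $\supp E$ intersect.

Let $\bar V$ be the closed surface obtained by capping $V$ with discs.
As $DE$ preserves each boundary component, it is represented by a non-trivial periodic homeomorphism of $\bar V$ with at least $b$ fixed points.
Each of its fixed points has index one, so the Lefschetz formula gives
\[b\leq 2-\tr\bigl(DE\mid H_1(\bar V;\Q)\bigr).\]
Write $1+X$ and $1+Y$ for the actions of $D$ and $E$ on $H_1(\bar V;\Q)$.
Then $X^2=Y^2=0$, and in particular $X$ has rank at most $h$.
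The braid relation reads $X+XYX=Y+YXY$.
Multiplying on the right by $Y$ shows that $-XY$ is an idempotent.
Thus $\tr(XY)\geq -h$, and the trace of $DE$ is $2h+\tr(XY)\geq h$.
We obtain $b+h\leq 2$, so $V$ is a one-holed torus.

On $V$ we therefore have $D=t_\alpha^m$ and $E=t_\beta^m$, the exponents being equal because $D$ and $E$ are conjugate.
The trace of the idempotent $-XY$ is $m^2i(\alpha,\beta)^2$, and it is at most $1$.
The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop-pair}}

We restrict $A$ and $B$ to $W$.
Then every curve of $\supp A$ intersects $\supp B$, and vice versa.
Let $D$ be the part of the multitwist $A$ supported on those curves $\alpha\in\supp A$ for which $B\alpha\in\supp A$, and put $D'=BDB^{-1}$.
By Lemma \ref{lem-cancel}, the set $\supp A$ is the disjoint union of $\supp D$ and $\supp D'$, and $A=DD'^{-1}$.
Thus
\[DAD^{-1}=A,\qquad DBD^{-1}=AB.\]
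The same construction for the pair $(B^{-1},A)$ gives multitwists $E$ and $E'=AEA^{-1}$ whose supports partition $\supp B$, with $B^{-1}=EE'^{-1}$ and
\[EBE^{-1}=B,\qquad EAE^{-1}=B^{-1}A.\]

We claim that $DED=EDE$.
The element $\gamma=DE$ conjugates $A$ to $B^{-1}$ and $B$ to $AB$.
Hence $\gamma D\gamma^{-1}$ is a multitwist with support in $\supp B$, and it conjugates $AB$ to $B^{-1}AB$.
The multitwist $E$ has the same two properties.
So $E^{-1}\gamma D\gamma^{-1}$ is a multitwist with support in $\supp B$ that commutes with $AB$, and therefore with $A$.
Every curve of $\supp B$ intersects $\supp A$, so this multitwist is trivial.
This proves the claim.

Conjugating by $A$, which commutes with $D$ and $D'$, and by $B$, which commutes with $E$ and $E'$, we see that each of $D$, $D'$ satisfies the braid relation with each of $E$, $E'$.
Take $\alpha\in\supp D$ and put $\alpha'=B\alpha$.
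By Lemma \ref{lem-braid}, the curve $\alpha$ intersects exactly two curves of $\supp B$, say $\beta\in\supp E$ and $\beta'\in\supp E'$, and meets each of them once.
Since $B$ fixes $\beta$ and $\beta'$, the curve $\alpha'$ also meets each of them once.
By Lemma \ref{lem-braid} again, none of these four curves intersects any further curve of $\supp A\cup\supp B$.
As $W$ is a block, there are no further curves.
For some $\epsilon=\pm1$ we thus have
\[A=(t_\alpha t_{\alpha'}^{-1})^\epsilon,\qquad B^{-1}=(t_\beta t_{\beta'}^{-1})^\epsilon,\qquad \beta'=A\beta.\]

A regular neighborhood $V$ of the chain $\alpha\cup\beta\cup\alpha'$ is homeomorphic to $S_{1,2}$.
It is cut by $\alpha\cup\alpha'$ into two pairs of pants, each containing one component of $\partial V$, and it contains $\beta'=A\beta$.
No component of $\partial V$ bounds a disc, because $\alpha\neq\alpha'$.
The four curves fill $W$, so $W=V$.
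This proves (i) for $A$, and the same argument applies to $B$.

Now collapse one component of $\partial W$ to a point $*$.
Then $\alpha$ and $\alpha'$ are the push-offs of a simple loop $a$ through $*$, which we orient so that $A=\push(a)$.
The curve $\beta$ crosses $a$ once.
Drag the crossing point along $a$ until it reaches $*$.
For one of the two directions of dragging, the resulting loop $b$ has push-offs $\beta$ and $\push(a)\beta=\beta'$.
Then $(a,b)$ is a dual pair and $B=\push(b)^{\pm1}$, which proves (ii).
\qed


\section{Images of BP maps}\label{sec-bp}

In this section and the next, $S$ is a closed surface of genus $g\geq 8$, and $f\colon \cali(S)\to\Mod(Z)$ is a homomorphism whose image is pure, irreducible and not cyclic.

\begin{prop}\label{prop-bp}
The image under $f$ of every BP map is a multitwist.
\end{prop}

We first note that a character of a Torelli group is non-zero on many disjoint subsurfaces.

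\begin{lem}\label{lem-spread}
Let $\Sigma\subset S$ be a $k$-handle with $3\leq k<g$, and let $\chi\colon\cali(\Sigma)\to\Z$ be a non-zero homomorphism.
Then $\Sigma$ contains $\lfloor k/2\rfloor$ disjoint $2$-handles $X_j$ such that $\chi$ is non-zero on each $\cali(X_j)$.
\end{lem}

\begin{proof}
Choose disjoint $2$-handles $X_j$ in $\Sigma$ and a BP map $\beta_j\in\cali(X_j)$ in each.
Let $\gamma$ range over the mapping classes supported in $\Sigma$.
By Theorem \ref{thm-johnson} (ii), the number $\chi(\gamma\beta_j\gamma^{-1})$ is a polynomial function of the image of $\gamma$ in $\Sp_{2k}(\Z)$.
This function is non-zero because the elements $\gamma\beta_j\gamma^{-1}$ generate $\cali(\Sigma)$.
The group $\Sp_{2k}(\Z)$ is Zariski dense in the irreducible variety $\Sp_{2k}$, so the product of these functions over $j$ is non-zero at some $\gamma$.
The $2$-handles $\gamma X_j$ are as required.
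\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bp}]
Every BP map is a product of commuting BP maps of genus one.
It is thus enough to treat a BP map $\beta$ of genus one.
Suppose that $f(\beta)$ has a pseudo-Anosov component $Q$.
Let $\Lambda$ be the group of those $\gamma\in\cali(S)$ for which $f(\gamma)$ preserves $Q$ and commutes on $Q$ with $f(\beta)$.
By Theorem \ref{thm-iva}, the group $f(\Lambda)$ induces an infinite cyclic subgroup of $\Mod(Q)$.
This defines a homomorphism $\chi\colon\Lambda\to\Z$ with $\chi(\beta)\neq 0$.
If $\chi(\gamma)\neq 0$, then $Q$ is a pseudo-Anosov component of $f(\gamma)$.
By Theorem \ref{thm-iva} again, we have:
\begin{itemize}
\item[$(*)$] If $\gamma\in\Lambda$ and $\chi(\gamma)\neq0$, then $\Lambda$ contains the centralizer of $\gamma$ in $\cali(S)$.
\end{itemize}
We will deduce that $\Lambda=\cali(S)$.
Irreducibility then gives $Q=Z$, so that the image of $f$ is cyclic, a contradiction.

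The curves of $\beta$ bound a subsurface $Y$ of genus $g-2$, and $\Lambda$ contains all elements of $\cali(S)$ supported in $Y$.
Cutting $Y$ into pieces of genus one along curves homologous to its boundary components, we write $\beta$ as a product of BP maps of genus one supported in $Y$.
One of them, say $t_ct_{c'}^{-1}$, is not killed by $\chi$.
Let $Y_1\subset Y$ be the piece bounded by $c$ and $c'$.
After exchanging $c$ and $c'$ if necessary, the component of $Y\setminus Y_1$ adjacent to $c'$ has positive genus.
It contains a pair of pants bounded by $c'$ and two curves $b_1$, $b_2$ that are non-separating in $Y$.
Let $u$ bound a $1$-handle in $Y_1$.
The lantern relation in the four-holed sphere bounded by $c$, $u$, $b_1$ and $b_2$ has the form
\[t_ct_{c'}^{-1}=(t_{x_1}t_{b_1}^{-1})(t_{x_2}t_{b_2}^{-1})\,t_u^{-1},\]
where $x_j$, $b_j$ and $u$ bound a pair of pants.
Each of the three factors is supported in a $2$-handle in $Y$, and hence in a $4$-handle in $Y$.
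So there is a $4$-handle $\Sigma$ such that $\cali(\Sigma)<\Lambda$ and $\chi$ is non-zero on $\cali(\Sigma)$.

Lemma \ref{lem-spread} gives disjoint $2$-handles $X_1$ and $X$ in $\Sigma$ with $\chi$ non-zero on $\cali(X_1)$ and on $\cali(X)$.
By $(*)$, the group $\Lambda$ contains $\cali(X_1^c)$, and $\chi$ is non-zero on this group because $X\subset X_1^c$.
As $X_1^c$ has genus at least six, Lemma \ref{lem-spread} gives disjoint $2$-handles $X_2,X_3,X_4\subset X_1^c$ with $\chi$ non-zero on each $\cali(X_j)$.
By $(*)$, the group $\Lambda$ contains $\cali(X_j^c)$ for $1\leq j\leq 4$.
Theorem \ref{thm-cp} now gives $\Lambda=\cali(S)$.
\end{proof}


\section{Images of disc-pushing subgroups}\label{sec-push}

We keep the assumptions of Section \ref{sec-bp}.
Let us call a separating curve in $S$ {\it thick} if both of its sides have genus at least two.

\begin{prop}\label{prop-push}
Let $s$ be a thick curve with $f(t_s)\neq 1$.
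Then there is a homeomorphism $F\colon S\to Z$ such that $f(t_s)=Ft_sF^{-1}$ and
\[F^{-1}f(\gamma)F\in\gamma\langle t_s\rangle\]
for every $\gamma\in\cali(S)$ fixing $s$.
In particular, $Z$ is closed.
\end{prop}

Let $\Sigma_+$ and $\Sigma_-$ be the two sides of $s$, and put $P_\pm=P(\Sigma_\pm)$.
These two groups commute, and both contain $t_s$.

The element $f(t_s)$ is a multitwist.
Indeed, $f(P_+)$ would preserve any pseudo-Anosov component of $f(t_s)$ and would induce a cyclic group on it, whereas by \eqref{eq-euler} a non-zero power of $t_s$ is a product of commutators in $P_+$.
Together with Proposition \ref{prop-bp}, this shows that $f(\tilde a)$ is a multitwist for every simple non-separating loop $a$ in $\bar\Sigma_\pm$.
Consequently, Proposition \ref{prop-pair} applies to $(f(\tilde a),f(\tilde b))$ for every dual pair $(a,b)$ in $\bar\Sigma_\pm$.

We fix a curve $e\in\supp f(t_s)$, and denote its exponent by $m\neq 0$.
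The group $f(P_+P_-)$ fixes $e$ and its sides.

\subsection{Blocks adjacent to $e$}

\begin{lem}\label{lem-adjacent}
The sides of $e$ can be labeled $+$ and $-$ so that the following holds for each sign $\epsilon$.
For every dual pair $(a,b)$ in $\bar\Sigma_\epsilon$, some block of $(f(\tilde a),f(\tilde b))$ lies on the side $\epsilon$ of $e$ and has $e$ as a boundary component.
\end{lem}

\begin{proof}
Let $\sigma$ be a maximal $f(P_+P_-)$-invariant multicurve containing $\supp f(t_s)$, and use the notation of Section \ref{subsec-line}.
For $P\in\{P_+,P_-\}$, call a side of $e$ {\it inactive} for $P$ if $f(P)$ induces a cyclic, possibly trivial, group on the component of $Z_\sigma$ on that side.

Each side is inactive for $P_+$ or for $P_-$.
For if $Q$ is a component of $Z_\sigma$, then $f(P_+P_-)$ induces an irreducible pure group on $Q$.
If the normal subgroup induced by $f(P_+)$ is non-trivial, then it contains a pseudo-Anosov element, and the group induced by $f(P_-)$ is cyclic by Theorem \ref{thm-iva}.

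Next fix $P=P_\epsilon$, and let $k$ be the genus of $\Sigma_\epsilon$.
Take a standard generating system $a_1,b_1,\ldots,a_k,b_k$ of $\pi_1(\bar\Sigma_\epsilon,*)$.
Let $C_j$ be the commutator of lifts of $f(\tilde a_j)$ and $f(\tilde b_j)$; it does not depend on the choice of lifts.
Put $C=C_1\cdots C_k$.
By \eqref{eq-euler}, this is a lift of $f(t_s)^{\pm(2k-2)}$.
By (L1) and (L2), it acts on $L_+$ and on $L_-$ by powers of $z$ which differ by $\pm m(2k-2)\neq 0$.
On the other hand, if a side is inactive for $P$, then by (L1) the lifts of elements of $f(P)$ act on the corresponding set $L_\pm$ through an abelian group.
In that case $C$ acts trivially on this set.
So at most one side is inactive for $P$.

We can therefore label the sides so that the side $-$ is inactive for $P_+$ and the side $+$ is inactive for $P_-$.
By symmetry, it suffices to treat $\epsilon=+$.
Then $C$ acts on $L_+$ as $z^{\pm m(2k-2)}$.

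Let $(a,b)$ be a dual pair, and choose the standard system so that $\langle a_1,b_1\rangle=\langle a,b\rangle$.
Put $A=f(\tilde a)$ and $B=f(\tilde b)$, and suppose that no block is as in the statement.
Let $\tau$ be the multicurve consisting of $e$, the boundary curves of the blocks of $(A,B)$, and the curves of $\supp A\cup\supp B$ not lying in a block.
Then $A$, $B$ and $f(t_s)$ fix $e$, and $A$ and $B$ induce the identity on the component of $Z_\tau$ on the side $+$ of $e$.
By (L1) for $\tau$, they have lifts with a common fixed point in $I_+$.
Since $t_s$ is central in $P_+$, the element $C_1$ is a commutator of words in these two lifts.
So $C_1$ has a fixed point in $I_+$, and its translation number is zero.

The set $L_+$ is invariant under all the $C_j$, and on it we have
\[C_2\cdots C_k=C_1^{-1}z^{\pm m(2k-2)}.\]
Thus the translation number of $C_2\cdots C_k$ on $I_+$ has absolute value at least $2k-2$.
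This contradicts Theorem \ref{thm-mw}, which bounds it by $2k-3$.
\end{proof}

\subsection{Assembling the blocks}

Let $Z_\pm$ be the component of $Z_{\{e\}}$ on the side $\pm$ of $e$.
Let $\bar Z_\pm$ be the surface obtained from $Z_\pm$ by collapsing that side of $e$ to a marked point $*$.
For the moment we do not exclude that $Z_+=Z_-$.

\begin{lem}\label{lem-side}
For each sign $\epsilon$, the surface $\bar Z_\epsilon$ is closed, and there is an isomorphism $\theta_\epsilon\colon\pi_1(\bar\Sigma_\epsilon,*)\to\pi_1(\bar Z_\epsilon,*)$ such that $f(\tilde a)$ induces $\push(\theta_\epsilon(a))$ on $\bar Z_\epsilon$ for every $a\in\pi_1(\bar\Sigma_\epsilon,*)$.
\end{lem}

\begin{proof}
Assume that $\epsilon=+$, and let $k$ be the genus of $\Sigma_+$.
Realize $\bar\Sigma_+$ as a $4k$-gon with opposite sides identified, with $*$ at its center.
The segments through $*$ joining the midpoints of opposite sides give simple loops $a_1,\ldots,a_{2k}$.
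They generate $\pi_1(\bar\Sigma_+,*)$, and any two of them form a dual pair.
Put $A_j=f(\tilde a_j)$.

For $j\neq l$, let $W_{jl}$ be the block of $(A_j,A_l)$ given by Lemma \ref{lem-adjacent}.
By Proposition \ref{prop-pair} (i), two curves $\alpha_j,\alpha_j'\in\supp A_j$ bound, together with the side $+$ of $e$, a pair of pants in $W_{jl}$.
This pair of pants is the component of the complement of $\supp A_j\cup\{e\}$ on the side $+$ of $e$, so it does not depend on $l$.
In $\bar Z_+$ it becomes an annular neighborhood of a simple loop $c_j$ based at $*$.
By Proposition \ref{prop-pair} (ii), we may orient $c_j$ so that, on $\bar Z_+$,
\[A_j=\push(c_j)A_j',\]
where $A_j'$ is the multitwist formed by the curves of $\supp A_j$ other than $\alpha_j$ and $\alpha_j'$.
Moreover, $(c_j,c_l)$ is a dual pair for all $j\neq l$.

The curves of $\supp A_j'$ can be isotoped off $W_{jl}$, which contains $c_j$ and $c_l$.
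They are therefore disjoint from all of the loops $c_1,\ldots,c_{2k}$.
The same is true of the curves of $\supp f(t_s)$ that remain essential in $\bar Z_+$, since they are disjoint from $e$ and from all $\alpha_j$ and $\alpha_j'$.
By taking geodesic representatives in $\bar Z_+\setminus\{*\}$, we realize all these disjointness relations at once.

The union of the $c_j$ is a rose with $2k$ petals, any two of which cross at $*$.
The cyclic order at $*$ is thus, up to numbering, that of the diagonals in the polygon above.
So a regular neighborhood $R$ of the rose has genus $k$ and connected boundary, and $c_1,\ldots,c_{2k}$ form a free basis of $\pi_1(R,*)$.
The multitwists $A_j'$ and $f(t_s)$ are supported off $R$.

Suppose that $\partial R$ does not bound a disc in $\bar Z_+$.
Then we can restrict $f(P_+)$ to $(R,*)$, where $f(\tilde a_j)$ induces $\push(c_j)$ and $f(t_s)$ induces the identity.
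As $\push$ is injective, we obtain a homomorphism $\pi_1(\bar\Sigma_+,*)\to\pi_1(R,*)$ sending $a_j$ to $c_j$.
This is impossible, because the $a_j$ satisfy a non-trivial relation and the $c_j$ do not.

Hence $\bar Z_+$ is the union of $R$ and a disc, and is closed of genus $k$.
The elements $A_j'$ and $f(t_s)$ are trivial on it.
The rule $a_j\mapsto c_j$ therefore defines a surjective homomorphism $\theta_+$ with the stated property.
It is an isomorphism because surface groups are Hopfian.
\end{proof}

\subsection{Proof of Proposition \ref{prop-push}}

By Lemma \ref{lem-side}, the curve $e$ separates the closed surface $Z$ into $Z_+$ and $Z_-$.
By the Dehn--Nielsen--Baer theorem, $\theta_\pm$ is induced by a homeomorphism $F_\pm\colon\Sigma_\pm\to Z_\pm$.

Let $\gamma\in\cali(S)$ fix $s$.
Then $\gamma$ preserves $\Sigma_\pm$ and normalizes $P_\pm$, and $f(\gamma)$ fixes $e$ and its sides.
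By Lemma \ref{lem-side}, the restriction of $f(\gamma)$ to $Z_\pm$ acts on $\pi_1(\bar Z_\pm,*)$ in the same way as $F_\pm\gamma F_\pm^{-1}$.
Hence
\begin{equation}\label{eq-sides}
f(\gamma)|_{Z_\pm}=F_\pm\circ\gamma|_{\Sigma_\pm}\circ F_\pm^{-1}\quad\text{in }\Mod(Z_\pm).
\end{equation}
The kernel of restriction to $Z_+$ and $Z_-$ is $\langle t_e\rangle$.
So for $\gamma\in P_+$, the element $f(\gamma)$ is the product of a power of $t_e$ and the mapping class $F_+\gamma F_+^{-1}$ supported in $Z_+$.
The powers of $t_e$ cancel in commutators.
Applying this to \eqref{eq-euler}, we find that $f(t_s)=t_e$ if $F_+$ preserves orientation, and that $f(t_s)=t_e^{-1}$ if it reverses orientation.
The same statement holds for $F_-$.
Thus $F_+$ and $F_-$ both preserve or both reverse orientation, and after isotopy they glue to a homeomorphism $F\colon S\to Z$.
It satisfies $f(t_s)=Ft_sF^{-1}$, and the remaining assertion follows from \eqref{eq-sides}.
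\qed


\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

If the image $G$ of $f$ is abelian, then $f$ factors through $\cali(S)/\calk(S)$ by Theorem \ref{thm-johnson} (i), since $G$ is torsion-free.
We assume from now on that $G$ is not abelian.

Let $\sigma$ be a maximal $G$-invariant multicurve in $S'$.
For each component $Q$ of $S'_\sigma$, the group $G$ induces an irreducible pure group $G_Q<\Mod(Q)$.
The mapping classes of $S'$ that are supported in $Q$ and induce an element of $G_Q$ form a central extension of $G_Q$, which is abelian if $G_Q$ is cyclic.
These extensions commute with each other, and their product contains $G$.
Hence $G_Z$ is not cyclic for some component $Z$.
It is then not abelian, by Theorem \ref{thm-iva}.
Let $f_Z\colon\cali(S)\to\Mod(Z)$ be the induced homomorphism.
The results of Sections \ref{sec-bp} and \ref{sec-push} apply to it.

\begin{lem}\label{lem-alive}
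There is a thick curve $s$ with $f_Z(t_s)\neq 1$.
\end{lem}

\begin{proof}
Suppose not.
Let $u_1,\ldots,u_4$ bound disjoint $1$-handles in $S$.
Any three of these curves bound a four-holed sphere together with a curve cutting off a $3$-handle.
In the corresponding lantern relation, the other four curves are thick.
So the product of any three of the commuting elements $f_Z(t_{u_j})$ is trivial.
These four elements are therefore equal and have trivial cube, and so they are trivial.
As $u_1$ is arbitrary, $f_Z$ kills $\calk(S)$.
Its image is then abelian, a contradiction.
\end{proof}

By Proposition \ref{prop-push}, the surface $Z$ is closed.
Thus $\sigma$ is empty, $Z=S'$ and $f_Z=f$.
Call a thick curve $s$ {\it active} if $f(t_s)\neq 1$, and for each active curve choose a homeomorphism $F_s$ as in Proposition \ref{prop-push}.
It may be replaced by any element of $F_s\langle t_s\rangle$.

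\begin{lem}\label{lem-compare}
Let $s$ be active, and let $u\neq s$ be a thick curve disjoint from $s$.
Then $u$ is active, and $F_s^{-1}F_u\in\langle t_s,t_u\rangle$.
\end{lem}

\begin{proof}
We have $F_s^{-1}f(t_u)F_s=t_ut_s^j$ for some $j$, so $u$ is active.
Then $f(t_u)=F_ut_uF_u^{-1}$ is a power of a single Dehn twist, and hence $j=0$.
It follows that $\varphi=F_s^{-1}F_u$ commutes with $t_u$, and by symmetry with $t_s$.
So $\varphi$ preserves orientation, fixes $s$ and $u$, and preserves each of the three components of $S_{\{s,u\}}$.

For every $\gamma\in\cali(S)$ fixing $s$ and $u$, we have $\varphi\gamma\varphi^{-1}\in\gamma\langle t_s,t_u\rangle$.
Let $Y$ be a component of $S_{\{s,u\}}$, and collapse one of its boundary components to a marked point.
Every point-pushing map of the resulting surface is induced by such an element $\gamma$, because $s$ and $u$ are separating.
Therefore $\varphi$ acts trivially on the fundamental group of that surface, and it induces the identity on $Y$.
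The lemma follows.
\end{proof}

Every thick curve is disjoint from the boundary of some $2$-handle.
By Lemmas \ref{lem-alive} and \ref{lem-compare}, there is thus a $2$-handle $X_1$ with active boundary.
Choose $2$-handles $X_2$, $X_3$, $X_4$ disjoint from $X_1$ and from each other, and put $s_j=\partial X_j$.
All four curves $s_j$ are active.
By Lemma \ref{lem-compare}, we may choose $F_{s_j}=F_{s_1}t_{s_1}^{n_j}$ for $j=2,3,4$, with integers $n_j$.
For distinct $j,l\geq 2$, the same lemma gives
\[t_{s_1}^{n_l-n_j}\in\langle t_{s_j},t_{s_l}\rangle,\]
so that $n_j=n_l$.
After changing $F_{s_1}$, all four homeomorphisms $F_{s_j}$ are equal to a single homeomorphism $F$.

Let $\beta\in\cali(X_j^c)$ be one of the generators in Theorem \ref{thm-johnson} (ii).
It is supported in a $2$-handle in $X_j^c$.
Choose another $2$-handle in $X_j^c$, disjoint from the first, and let $u$ be its boundary.
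By Lemma \ref{lem-compare}, the curve $u$ is active and $F^{-1}F_u\in\langle t_{s_j},t_u\rangle$.
This last group commutes with $\beta$ and with $t_u$.
Proposition \ref{prop-push}, applied to $s_j$ and to $u$, now gives
\[F^{-1}f(\beta)F\in\beta\langle t_{s_j}\rangle\cap\beta\langle t_u\rangle=\{\beta\}.\]
So $f$ agrees with conjugation by $F$ on each $\cali(X_j^c)$.
By Theorem \ref{thm-cp}, it does so on $\cali(S)$.
\qed


\section{Proof of Theorem \ref{thm-level}}\label{sec-level}

Let $f\colon\Gamma\to\Mod(S')$ be a homomorphism with pure image.
We apply Theorem \ref{thm-main} to its restriction to $\cali(S)$.

Suppose first that this restriction is conjugation by a homeomorphism $F$.
For each $\gamma\in\Gamma$, the element $\gamma^{-1}F^{-1}f(\gamma)F$ centralizes $\cali(S)$.
It then fixes every separating curve in $S$, and is therefore trivial.
So $f$ is conjugation by $F$.

Suppose next that $f(\cali(S))$ is abelian.
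Then $f(\cali(S))\otimes\Q$ is a $\Gamma$-equivariant quotient of the module $\wedge^3H/H$ in Theorem \ref{thm-johnson} (i).
The image of $\Gamma$ in $\Sp(H)$ is Zariski dense, so this quotient is zero or is all of $\wedge^3H/H$.
Choose a non-separating curve $c$ and $n\geq 1$ with $t_c^n\in\Gamma$.
The group generated by $f(\cali(S))$ and $f(t_c^n)$ is solvable.
By Birman--Lubotzky--McCarthy \cite{blm}, solvable subgroups of mapping class groups are virtually abelian.
Hence a non-zero power of $t_c$ acts trivially on $f(\cali(S))\otimes\Q$.
No such power acts trivially on $\wedge^3H/H$.
So $f(\cali(S))$ is a torsion group, and is trivial by purity.

Thus $f$ factors through $\Gamma/\cali(S)$, a finite index subgroup of $\Sp_{2g}(\Z)$.
By Farb--Masur \cite{farb-masur}, every homomorphism from an irreducible lattice of higher rank to a mapping class group has finite image.
Being pure, the image of $f$ is trivial.
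This proves assertion (i).

Assertion (ii) follows from assertion (i).
Indeed, $\Mod(S')[m]$ is pure for $m\geq3$, congruence subgroups are respected by homeomorphisms, and $\Mod(S)[\ell]$ is contained in $\Mod(S)[m]$ exactly when $m$ divides $\ell$.
\qed


\begin{thebibliography}{99}

\bibitem{als}J. Aramayona, C. J. Leininger and J. Souto, Injections of mapping class groups, {\it Geom. Topol.} {\bf 13} (2009), 2523--2541.

\bibitem{as}J. Aramayona and J. Souto, Homomorphisms between mapping class groups, {\it Geom. Topol.} {\bf 16} (2012), 2285--2341.

\bibitem{as-survey}J. Aramayona and J. Souto, Rigidity phenomena in the mapping class group, in {\it Handbook of Teichm\"uller theory, Vol.\ VI}, 131--165, Eur. Math. Soc., Z\"urich, 2016.

\bibitem{blm}J. S. Birman, A. Lubotzky and J. McCarthy, Abelian and solvable subgroups of the mapping class groups, {\it Duke Math. J.} {\bf 50} (1983), 1107--1120.

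\bibitem{bm}T. Brendle and D. Margalit, Commensurations of the Johnson kernel, {\it Geom. Topol.} {\bf 8} (2004), 1361--1384.

\bibitem{bm-normal}T. Brendle and D. Margalit, Normal subgroups of mapping class groups and the metaconjecture of Ivanov, {\it J. Amer. Math. Soc.} {\bf 32} (2019), 1009--1070.

\bibitem{bridson}M. R. Bridson, Semisimple actions of mapping class groups on CAT(0) spaces, in {\it Geometry of Riemann surfaces}, 1--14, London Math. Soc. Lecture Note Ser., 368, Cambridge Univ. Press, 2010.

\bibitem{cs}L. Chen and N. Salter, The Birman exact sequence does not virtually split, {\it Math. Res. Lett.} {\bf 28} (2021), 383--413.

\bibitem{cep}T. Church, M. Ershov and A. Putman, On finite generation of the Johnson filtrations, {\it J. Eur. Math. Soc.} {\bf 24} (2022), 2875--2914.

\bibitem{cp}T. Church and A. Putman, Generating the Johnson filtration, {\it Geom. Topol.} {\bf 19} (2015), 2217--2255.

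\bibitem{depool-braid}R. De Pool, Braided multitwists, preprint.

\bibitem{depool-hom}R. De Pool, Homomorphisms between pure mapping class groups, preprint, 2024.

\bibitem{ehn}D. Eisenbud, U. Hirsch and W. Neumann, Transverse foliations of Seifert bundles and self homeomorphism of the circle, {\it Comment. Math. Helv.} {\bf 56} (1981), 638--660.

\bibitem{farb-ivanov}B. Farb and N. V. Ivanov, The Torelli geometry and its applications: research announcement, {\it Math. Res. Lett.} {\bf 12} (2005), 293--301.

\bibitem{fm}B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton Math. Ser., 49, Princeton Univ. Press, 2012.

\bibitem{farb-masur}B. Farb and H. Masur, Superrigidity and mapping class groups, {\it Topology} {\bf 37} (1998), 1169--1176.

\bibitem{fathi}A. Fathi, Dehn twists and pseudo-Anosov diffeomorphisms, {\it Invent. Math.} {\bf 87} (1987), 129--151.

\bibitem{hk}W. J. Harvey and M. Korkmaz, Homomorphisms from mapping class groups, {\it Bull. London Math. Soc.} {\bf 37} (2005), 275--284.

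\bibitem{iva}N. V. Ivanov, {\it Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr., 115, Amer. Math. Soc., 1992.

\bibitem{johnson-gen}D. Johnson, Homeomorphisms of a surface which act trivially on homology, {\it Proc. Amer. Math. Soc.} {\bf 75} (1979), 119--125.

\bibitem{johnson2}D. Johnson, The structure of the Torelli group II: A characterization of the group generated by twists on bounding curves, {\it Topology} {\bf 24} (1985), 113--126.

\bibitem{johnson3}D. Johnson, The structure of the Torelli group III: The abelianization of $\mathcal{I}$, {\it Topology} {\bf 24} (1985), 127--144.

\bibitem{kida}Y. Kida, Automorphisms of the Torelli complex and the complex of separating curves, {\it J. Math. Soc. Japan} {\bf 63} (2011), 363--417.

\bibitem{kida-cohopf}Y. Kida, The co-Hopfian property of the Johnson kernel and the Torelli group, {\it Osaka J. Math.} {\bf 50} (2013), 309--337.

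\bibitem{ph}R. C. Penner and J. L. Harer, {\it Combinatorics of train tracks}, Ann. of Math. Stud., 125, Princeton Univ. Press, 1992.

\bibitem{sha}K. J. Shackleton, Combinatorial rigidity in curve complexes and mapping class groups, {\it Pacific J. Math.} {\bf 230} (2007), 217--232.

\bibitem{wood}J. W. Wood, Bundles with totally disconnected structure group, {\it Comment. Math. Helv.} {\bf 46} (1971), 257--273.

\end{thebibliography}
\end{document}
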